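\documentclass[12pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem*{rmks}{Remarks}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\ddbar}{i\partial\bar\partial}
\newcommand{\sm}{\setminus}
\newcommand{\cinf}{C^\infty}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Aut}{\mathrm{Aut}}

\begin{document}

\title[Infinite chains and holomorphic convexity]{Infinite chains and holomorphic convexity of universal coverings of projective surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective surface whose fundamental group does not have Kazhdan's property~(T), or has some linear representation with infinite image. We show that the universal covering of $X$ is holomorphically convex if and only if it contains no infinite chain of compact curves. One case is left aside: fibrations in which the fiber group has an infinite amenable image with no infinite linear representation. No faithfulness is assumed. In particular, for these surfaces a large fundamental group implies a Stein universal covering.
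\end{abstract}

\maketitle

\section*{Introduction}

By a theorem of Napier~\cite{Na}, extended by Col\c toiu~\cite{Co} and by Fraboni and Napier~\cite{FN}, a compact curve has a neighborhood whose lifting to a covering space is pseudoconvex unless the lifting of the curve contains an infinite chain. Here an \emph{infinite chain} is a noncompact connected analytic set of pure dimension~$1$ whose irreducible components are all compact. Holomorphic functions are constant on such a set, so a holomorphically convex space contains none. The goal of this paper is to prove that, for a wide class of projective surfaces, infinite chains are also the only \emph{global} obstruction to holomorphic convexity of the universal covering.

Shafarevich asked whether the universal covering of a projective manifold is always holomorphically convex. The answer is positive when the fundamental group has a faithful linear representation; see Katzarkov and Ramachandran~\cite{KR} for reductive coverings of surfaces, and Eyssidieux, Katzarkov, Pantev, and Ramachandran~\cite{EKPR} in general. Bogomolov and Katzarkov~\cite{BK} proposed fibered surfaces as a source of counterexamples, and two counterexamples have now been announced. The first~\cite{OA1} is a fibered surface whose universal covering contains an infinite chain. The second~\cite{OA2} is a fourfold whose universal covering is not Stein although it has no compact analytic subset of positive dimension; that is, the fundamental group is \emph{large} in the sense of Koll\'ar~\cite{Ko}. This leaves the question of whether anything other than an infinite chain can go wrong in dimension~$2$.

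A \emph{fibration} $p\colon X\to T$ of a smooth projective surface is a surjective morphism with connected fibers onto a smooth curve. Its \emph{fiber group} is the image $Q$ in $\pi_1(X)$ of the fundamental group of a smooth fiber. It is a finitely generated normal subgroup. We call $p$ \emph{exceptional} if $\pi_1(X)/Q$ is infinite, $Q$ is infinite and amenable, and every subgroup of finite index in $Q$ has finite abelianization.

The main result is the following.

\begin{thm}\label{main}
Let $X$ be a connected smooth projective surface with no exceptional fibration. Assume that $\pi_1(X)$ does not have property~\textup{(T)}, or that it has a finite-dimensional complex representation with infinite image. Then the universal covering of $X$ is holomorphically convex if and only if it contains no infinite chain. In particular, if $\pi_1(X)$ is large, then the universal covering is Stein.
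\end{thm}

The principal step is a global version of the theorem quoted at the beginning. It requires neither algebraicity nor any hypothesis on the singular fibers.

\begin{thm}\label{fibered}
Let $p\colon Y\to B$ be a proper surjective holomorphic map with connected fibers from a connected smooth complex surface onto a noncompact Riemann surface. Let $M\to Y$ be a connected Galois covering. Assume that the fundamental group of a smooth fiber has nonamenable image in the covering group. Then $M$ is holomorphically convex if and only if it contains no infinite chain.
\end{thm}

For a fibered surface, this reduces the question of Shafarevich to finitely many conditions on the singular fibers.

\begin{cor}\label{topological}
Let $p\colon X\to T$ be a fibration whose fiber group is nonamenable and of infinite index in $\pi_1(X)$. Call an irreducible curve in $X$ \emph{small} if the fundamental group of its normalization has finite image in $\pi_1(X)$. Then the universal covering of $X$ is holomorphically convex if and only if $\pi_1(Z)$ has finite image in $\pi_1(X)$ for every connected union $Z$ of small components of a fiber.
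\end{cor}

\begin{rmks}
1. The hypothesis on $\pi_1(X)$ in Theorem~\ref{main} holds if some finite \'etale covering of $X$ is irregular. It also holds if $\pi_1(X)$ has an unbounded action on a tree, a CAT(0) cube complex, or a Hilbert space. There is no exceptional fibration if every finitely generated amenable normal subgroup of $\pi_1(X)$ is virtually solvable, as is the case for hyperbolic groups.

2. The theorem fails in higher dimensions, as one sees by multiplying the fourfold of~\cite{OA2} by a curve of genus~$2$. It also fails for intermediate coverings: an infinite cyclic covering of a simple abelian surface has neither compact curves nor nonconstant holomorphic functions.

3. For a family of curves over the disk without singular fibers, every covering is holomorphically convex by a theorem of Ohsawa~\cite{Oh2}. In the presence of singular fibers, the results of \cite{Na}, \cite{CV}, and \cite{FN} are local on the base. The passage from local to global is not formal, as the example of Skoda~\cite{Sk} shows. Our method for it is inspired by Grauert's bumping technique and by the use of bounded exhaustion functions in Stehl\'e's work on the Serre problem~\cite{St}.

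4. Two cases are not settled here: surfaces with an exceptional fibration, and surfaces whose fundamental group has property~(T) and only finite linear images. We know of no example of an exceptional fibration.
\end{rmks}

\section{Preliminaries}\label{prelim}

In this section we state the known results on which the proofs depend. The first is the case $q=1$ of \cite[Theorem~0.1]{FN}; recall that every compact curve is projective.

\begin{thm}[Fraboni--Napier]\label{FN}
Let $C$ be a compact analytic subset of dimension~$1$ in a connected complex manifold $Y$. Then $C$ has a neighborhood $\Omega$ with the following property. For every connected covering $\Upsilon\colon M\to Y$ such that $\Upsilon^{-1}(C)$ contains no infinite chain, there is a $\cinf$ exhaustion function on $M$ which is plurisubharmonic on $\Upsilon^{-1}(\Omega)$.
\end{thm}

\begin{thm}[Ohsawa~\cite{Oh1}]\label{Oh}
A connected smooth complex surface with a $\cinf$ plurisubharmonic exhaustion function and a nonconstant holomorphic function is holomorphically convex.
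\end{thm}

\begin{thm}[{\cite[Theorem~1]{EKPR}}]\label{EKPR}
Let $X$ be a connected projective manifold with universal covering $M$, and let $n\geq1$. Then $\pi_1(X)$ has a normal subgroup $H$, contained in the kernel of every representation $\pi_1(X)\to\GL_n(\C)$, such that $M/H$ is holomorphically convex.
\end{thm}

\begin{thm}[Mok~\cite{Mo}, Korevaar--Schoen~\cite{KS}]\label{MKS}
Let $X$ be a compact Riemannian manifold whose fundamental group does not have property~\textup{(T)}. Then there are an affine isometric action of $\pi_1(X)$ on a real Hilbert space and a nonconstant equivariant harmonic map from the universal covering of $X$ to that space.
\end{thm}

We also need the standard description of the fundamental group of a fibered surface (see, for example, \cite{CKO}). Let $p\colon X\to T$ be a fibration with fiber group $Q$, and let $M$ be the universal covering of~$X$. Then $\pi_1(X)/Q$ is the orbifold fundamental group of $T$, where each point is weighted by the multiplicity of its fiber. Suppose this group is infinite. Then it is a cocompact Fuchsian or Euclidean group. In particular, it is linear, and it has a subgroup of finite index which is the fundamental group of a closed orientable surface of positive genus. Moreover, $p$ lifts to a proper surjective holomorphic map with connected fibers
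\begin{equation}\label{lifted}
M/Q\longrightarrow B,
\end{equation}
where $B$ is the disk or the plane.

\section{Plurisubharmonic functions near a nonamenable fiber}\label{nearfiber}

Throughout this section and the next, $p\colon Y\to B$ and $M\to Y$ are as in Theorem~\ref{fibered}. We write $f\colon M\to B$ for the composition, and $M_A=f^{-1}(A)$ for $A\subset B$. A statement holds \emph{over} $A$ if it holds on $M_A$. Functions on $B$ are identified with their pullbacks.

The goal of this section is to produce plurisubharmonic functions which vanish over one part of a disk and grow as fast as we wish over another. Nonamenability is used only in the following proposition.

\begin{prop}\label{negative}
Every regular value $t_0$ of $p$ has a neighborhood $U$ over which there is a negative $\cinf$ plurisubharmonic function $g$ such that the set
\[
\{x\in M_L\mid g(x)\leq-\eta\}
\]
is compact for every compact set $L\subset U$ and every $\eta>0$.
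\end{prop}

\begin{proof}
Fix a conformal metric on $F=p^{-1}(t_0)$, and let $F'$ be a connected component of $f^{-1}(t_0)$. Then $F'$ is a Galois covering of $F$ with nonamenable group. By a theorem of Brooks~\cite{Br}, the bottom $\lambda_0$ of the spectrum of $-\Delta$ on $L^2(F')$ is positive. Fix $\lambda\in(0,\lambda_0)$ and a nonzero $\cinf$ function $\rho\geq0$ with compact support in $F'$. The function
\[
v=(-\Delta-\lambda)^{-1}\rho=\int_0^\infty e^{\lambda\tau}e^{\tau\Delta}\rho\,d\tau
\]
is positive, smooth, and square integrable, and $-\Delta v=\lambda v+\rho\geq\lambda v$. Off the support of $\rho$, it is an eigenfunction on a surface of bounded geometry. By the Harnack inequality and interior estimates, $v$ tends to $0$ at infinity, and the derivatives of $\log v$ of orders $1$, $2$, and $3$ are bounded on $F'$.

The covering group permutes the components of $f^{-1}(t_0)$ transitively. We transport $v$ to the $j$th component and multiply it there by $1/j$. This gives a function, still denoted by $v$, with the same properties on all of $f^{-1}(t_0)$.

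Let $t$ be a coordinate centered at $t_0$. A $\cinf$ trivialization of $p$ over a small disk lifts to a trivialization of $f$, and we use it to extend $v$ to a function $w$ independent of~$t$. Cover $F$ by finitely many holomorphic charts of $Y$ of the form $(t,z)$, and lift these charts to~$M$. After shrinking the charts, the derivatives of $\log w$ of orders $1$, $2$, and $3$ are uniformly bounded in all of the lifted charts. The quotient $-w_{z\bar z}/w$ is bounded below by a positive constant for $t=0$, and it has bounded first derivatives. Hence there are constants $c,C,\epsilon>0$ such that, over $\{|t|<\epsilon\}$,
\[
-w_{z\bar z}\geq cw
\qquad\text{and}\qquad
|w_t|,\ |w_{\bar z}|,\ |w_{t\bar z}|,\ |w_{t\bar t}|\leq Cw.
\]

For $A>\max(2,1/\epsilon)$, set $U=\{|t|<1/A\}$ and $g=-(1-A|t|^2)w$. On $U$ we have $A|t|<1$ and $\frac12\leq1-A|t|^2\leq1$. Therefore
\[
g_{z\bar z}\geq\tfrac12cw,\qquad |g_{t\bar z}|\leq2Cw,\qquad g_{t\bar t}\geq(A-3C)w.
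\]
Thus $g$ is strictly plurisubharmonic if $A$ is sufficiently large. The compactness assertion holds because $-w\leq g<0$ and $v$ tends to $0$ at infinity.
\end{proof}

\begin{lem}\label{peak}
Let $U$ be an open subset of $B$ over which there is a function $g$ as in Proposition~\ref{negative}. Let $\ell$ be a $\cinf$ subharmonic function on $U$, let $L$ be a compact subset of $\{\ell>0\}$, and let $\Theta$ be a continuous function on $M_L$. Then there is a $\cinf$ plurisubharmonic function $u\geq0$ over $U$ such that $u=0$ over $\{\ell\leq0\}$ and $u\geq\Theta$ over $L$.
\end{lem}

\begin{proof}
Choose $\eta>0$ with $\ell\geq2\eta$ on $L$. Choose a $\cinf$ convex function $\kappa$ on $\R$ which vanishes on $(-\infty,0]$ and is positive on $(0,\infty)$. For $k\geq0$, set
\[
S_k=\{x\in M_L\mid \ell+kg\geq\eta\text{ at }x\}.
\]
These sets decrease, $S_0=M_L$, and their intersection is empty. The set $M_L\sm S_{k+1}$ lies in the compact set $\{x\in M_L\mid g(x)\leq-\eta/(k+1)\}$. Hence there is a constant $N_k>0$ with $N_k\kappa(\eta)\geq\Theta$ on $S_k\sm S_{k+1}$. The sum
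\[
u=\sum_{k=0}^\infty N_k\,\kappa(\ell+kg)
\]
is locally finite, since $g$ is negative and continuous. Each term is nonnegative and plurisubharmonic and vanishes over $\{\ell\leq0\}$. The $k$th term is at least $\Theta$ on $S_k\sm S_{k+1}$.
\end{proof}

\section{Patching over the base}\label{patching}

In this section we prove Theorem~\ref{fibered}. We start from the functions which Theorem~\ref{FN} provides near the singular fibers, and we enlarge their domain in small steps. There is no control on their growth, but by Lemma~\ref{peak} none is needed.

\begin{defn}
For an open set $W\subset B$, a function $\Phi$ is \emph{admissible over} $W$ if it is a $\cinf$ plurisubharmonic function on $M_W$, $\Phi\geq2$, and $\Phi$ exhausts $M_L$ for every compact set $L\subset W$.
\end{defn}

\begin{lem}\label{shell}
Let $B'\subset B$ be open, let $\psi\colon B'\to[-\infty,\infty)$ be continuous, let $a<b$, and let $\eta>0$. Assume that the set
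\[
A=\{a-\eta\leq\psi\leq b+\eta\}
\]
is compact and contains no critical value of $p$, and that $\psi$ is $\cinf$ and strictly subharmonic near $A$. If $\Phi$ is admissible over $\{\psi<a\}$, then there is an admissible function over $\{\psi<b\}$ which is equal to $\Phi$ over $\{\psi\leq a-\eta\}$.
\end{lem}

\begin{proof}
By compactness and Proposition~\ref{negative}, there are constants $r,\sigma>0$ with the following property. Each point $s\in A$ is the center of a coordinate disk $D_s=\{|t|<r\}\subset B'$ on which $\psi-\sigma|t|^2$ is $\cinf$ and subharmonic and over which there is a function $g$ as in that proposition. Fix $\epsilon>0$ with
\[
3\epsilon\leq\eta\qquad\text{and}\qquad5\epsilon\leq\sigma r^2/4.
\]
Let $c\in[a,b]$, and let $\Phi$ be admissible over $\{\psi<c\}$. It suffices to find an admissible function over $\{\psi<c+\epsilon\}$ which is equal to $\Phi$ over $\{\psi\leq c-3\epsilon\}$. The lemma then follows in finitely many steps.

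Let $A_c=\{c-2\epsilon\leq\psi\leq c+\epsilon\}\subset A$. Choose a continuous exhaustion function $\Theta\geq2$ on $M_{A_c}$ with
\[
\Theta\geq\Phi+2\quad\text{over }\{c-2\epsilon\leq\psi\leq c-\epsilon\}.
\]
For $s\in A_c$, consider the subharmonic function
\[
\ell_s=\psi-c+3\epsilon-\sigma|t|^2\qquad\text{on }D_s.
\]
We have $\ell_s(s)>0$. We also have $\ell_s\leq0$ at the points where $\psi\leq c-3\epsilon$, and at the points where $|t|\geq r/2$ and $\psi\leq c+2\epsilon$.

Write $A_c$ as the union of finitely many compact sets $L_j$, each contained in some set $\{\ell_{s_j}>0\}$. Apply Lemma~\ref{peak} to $\ell_{s_j}$, $L_j$, and $\Theta$. The resulting function, restricted to the part of its domain where $\psi<c+2\epsilon$, vanishes over $\{|t|\geq r/2\}$. It therefore extends by zero to a $\cinf$ plurisubharmonic function over $\{\psi<c+2\epsilon\}$. The sum $u$ of these extensions satisfies
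\[
u=0\quad\text{over }\{\psi\leq c-3\epsilon\},\qquad u\geq\Theta\quad\text{over }A_c.
\]

Let $\mathcal M$ be a regularized maximum; that is, a $\cinf$ convex function on $\R^2$ which is nondecreasing in each variable, with $\mathcal M(x,y)\geq\max(x,y)$ and with equality for $|x-y|\geq1$. Set
\[
\Phi'=\begin{cases}
\mathcal M(\Phi,u)&\text{over }\{\psi<c-\epsilon\},\\
u&\text{over }\{c-2\epsilon<\psi<c+\epsilon\}.
\end{cases}
\]
The two definitions agree on the overlap, where $u\geq\Phi+2$. So $\Phi'$ is $\cinf$ and plurisubharmonic. Over $\{\psi\leq c-3\epsilon\}$ we have $u=0$ and $\Phi\geq2$, so $\Phi'=\Phi$ there. Finally, $\Phi'\geq\Phi$ over $\{\psi\leq c-2\epsilon\}$, and $\Phi'\geq\Theta$ over the rest of $\{\psi<c+\epsilon\}$. Thus $\Phi'$ is admissible.
\end{proof}

We now fix a $\cinf$ strictly subharmonic exhaustion function $\psi_0$ on $B$. To pass the critical values, which form a closed discrete set, we give $\psi_0$ small logarithmic poles at them.

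\begin{lem}\label{step}
Assume that $M$ contains no infinite chain. If $\Phi$ is admissible over $\{\psi_0<a\}$, then there is an admissible function over $\{\psi_0<a+1\}$ which is equal to $\Phi$ over $\{\psi_0<a-2\}$.
\end{lem}

\begin{proof}
Choose $c\in(a-1,a)$ and $\eta\in(0,1/4)$ such that $c+3\eta<a$ and such that no critical value of $p$ lies in $\{|\psi_0-c|\leq3\eta\}$. Let $t_1,\dots,t_m$ be the critical values in $\{c<\psi_0\leq a+3\}$, and let $B'=\{\psi_0<a+4\}$. Choose disjoint disks
\[
V_j\Subset\{c+2\eta<\psi_0<a+4\}
\]
such that $t_j$ is the only critical value in $V_j$. Apply Theorem~\ref{FN} to the fiber $p^{-1}(t_j)$. Since $p$ is proper, we may shrink $V_j$ so that there is an admissible function over it.

Let $h$ be a holomorphic function on $B$ whose zeros are exactly $t_1,\dots,t_m$. For small $\delta>0$, the function $\psi=\psi_0+\delta\log|h|^2$ on $B'$ satisfies
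\[
\psi\leq\psi_0+\eta\quad\text{on }B',\qquad
\psi\geq\psi_0-\eta\quad\text{on }B'\sm\bigcup_jV_j.
\]
It is $\cinf$ and strictly subharmonic away from the points $t_j$. The set $\{\psi<c+\eta\}$ is contained in the disjoint union of $\{\psi_0<c+2\eta\}$ and the disks $V_j$. Using $\Phi$ over the former set and the functions chosen above over the disks, we get an admissible function over $\{\psi<c+\eta\}$.

The set $\{c\leq\psi\leq a+2+\eta\}$ is compact in $B'$, because it lies in $\{\psi_0\leq a+2+2\eta\}\cup\bigcup_j\overline V_j$. It contains no critical value. For we have $\psi<c$ at the critical values with $\psi_0\leq a+3$, and $\psi>a+3-\eta$ at the others. Lemma~\ref{shell} now gives an admissible function over $\{\psi<a+2\}$ which is unchanged over $\{\psi\leq c\}$. These two sets contain $\{\psi_0<a+1\}$ and $\{\psi_0<a-2\}$, respectively.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fibered}]
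Necessity was noted in the introduction. Assume that $M$ contains no infinite chain. Starting with a number $a$ for which $\{\psi_0<a\}$ is empty, apply Lemma~\ref{step} repeatedly. The resulting sequence of functions is eventually constant over each compact subset of $B$, so its limit $\Phi$ is admissible over $B$. Then $\Phi+\psi_0\circ f$ is a $\cinf$ plurisubharmonic exhaustion function on $M$. Nonconstant holomorphic functions on $B$ lift to $M$, so Theorem~\ref{Oh} applies.
\end{proof}

\section{Plurisubharmonic functions of maximal rank}\label{rank2}

Throughout the rest of the paper, $X$ denotes a connected smooth projective surface, $\Gamma$ its fundamental group, and $\Upsilon\colon M\to X$ its universal covering. We let $\omega$ be the positive curvature form of an ample line bundle $\mathcal L$ on $X$, normalized so that $\ddbar\log|s|^2=-\omega$ for each nonvanishing local holomorphic section $s$. Forms and bundles on $X$ are identified with their liftings.

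In this section we treat the situations in which no fibration is involved. The arguments are close to those of \cite{Na}, \cite{Co}, and \cite{KR}, and we include them for completeness.

\begin{prop}\label{big}
Assume that $M$ contains no infinite chain. Then $M$ is holomorphically convex in each of the following cases:
\begin{enumerate}
\item[(a)] There is a normal subgroup $H\subset\Gamma$ such that $M/H$ is holomorphically convex with Remmert reduction of dimension~$2$.
\item[(b)] There is a holomorphic map $F$ from $M$ to a complex Hilbert space which has rank~$2$ at some point and is equivariant for an affine isometric action of $\Gamma$.
\end{enumerate}
\end{prop}

\begin{lem}\label{poles}
Assume that $M$ contains no infinite chain, and let $C\subset X$ be a curve. Suppose that, for each neighborhood $\Omega'$ of $C$, there is a continuous function $v\colon M\to[-\infty,\infty)$ such that
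\begin{enumerate}
\item[(i)] on $\{v>-\infty\}$, $v$ is $\cinf$ and $\ddbar v\geq\omega$; and
\item[(ii)] on $M\sm\Upsilon^{-1}(\Omega')$, $v$ is bounded below.
\end{enumerate}
Then $M$ has a $\cinf$ plurisubharmonic exhaustion function.
\end{lem}

\begin{proof}
By Theorem~\ref{FN}, there are a neighborhood $\Omega$ of $C$ and a $\cinf$ exhaustion function $\varphi\geq0$ on $M$ which is plurisubharmonic on $\Upsilon^{-1}(\Omega)$. Choose an open neighborhood $\Omega'\Subset\Omega$ of $C$ and a corresponding function $v$. Let $\tau$ be the lifting of a nonnegative $\cinf$ function on $X$ which is supported in $\Omega$ and equal to $1$ near $\overline{\Omega'}$.

Smoothing the distance from a point and multiplying by a small constant, we get a $\cinf$ exhaustion function $r\geq0$ on $M$ with $\ddbar r\geq-\omega/2$. The function $w=v+r$ satisfies $\ddbar w\geq\omega/2$ where it is finite, and it exhausts the closed set $E=M\sm\Upsilon^{-1}(\Omega')$. Hence there is a $\cinf$ convex nondecreasing unbounded function $\chi$ on $\R$, vanishing near $-\infty$, such that
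\[
\tfrac12\chi'(w)\,\omega+\ddbar(\tau\varphi)\geq0\qquad\text{on }E.
\]
The function $\chi(w)+\tau\varphi$ is $\cinf$ on $M$. Its Levi form is nonnegative on $E$ by the choice of $\chi$, and on $\Upsilon^{-1}(\Omega')$ because there it is a sum of plurisubharmonic functions. It is at least $\chi(w)$ on $E$ and at least $\varphi$ elsewhere, so it exhausts $M$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{big}]
In both cases $M$ has a nonconstant holomorphic function. By Theorem~\ref{Oh}, it suffices to verify the hypothesis of Lemma~\ref{poles}.

(a) Let $Y=M/H$, and let $\pi\colon Y\to S$ be the Remmert reduction. The union $E$ of the fibers of positive dimension is an analytic set invariant under $\Gamma/H$. It therefore lies over a curve $C\subset X$. The sheaf $\pi_*\mathcal L^{-1}$ is coherent, $S$ is Stein, and $\pi$ is an isomorphism off $E$. By Cartan's Theorem~A, there are countably many sections $s_j\in H^0(Y,\mathcal L^{-1})$ with no common zero outside $E$. For positive constants $c_j$ decreasing sufficiently fast, the series $\sum c_j|s_j|^2$ converges in the $\cinf$ topology. Its logarithm $\rho$ is finite off $E$ and satisfies $\ddbar\rho\geq\omega$ where it is finite.

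Let $u$ be a $\cinf$ plurisubharmonic exhaustion function on $Y$. Given $\Omega'$, we may choose a $\cinf$ convex increasing function $\chi$ such that $\rho+\chi(u)\geq0$ outside the lifting of $\Omega'$. The pullback of $\rho+\chi(u)$ to $M$ satisfies (i) and (ii).

(b) The form $\theta=\ddbar\|F\|^2$ depends only on the Hermitian form induced by $dF$, so it descends to a closed semipositive form on $X$. By the hypothesis on the rank, $\int_X\theta^2>0$. By a theorem of Demailly and P\u aun \cite[Theorem~2.12]{DP}, the class of $\theta$ contains a K\"ahler current, and by \cite{De} we may take this current to have analytic singularities. Thus there are a constant $\epsilon>0$, a curve $C$, and a continuous function $\rho\colon X\to[-\infty,\infty)$ which is finite off $C$, such that $\rho$ is $\cinf$ and
\[
\theta+\ddbar\rho\geq\epsilon\omega
\]
wherever $\rho$ is finite. We may take $v=\epsilon^{-1}(\|F\|^2+\rho\circ\Upsilon)$.
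\end{proof}

\section{Equivariant maps to a Hilbert space}\label{hilbert}

The goal of this section is the following alternative. Factorization arguments of this kind are familiar in the theory of harmonic maps from K\"ahler manifolds.

\begin{prop}\label{alternative}
If $\Gamma$ does not have property~\textup{(T)}, then either there is a map $F$ as in Proposition~\ref{big}\textup{(b)}, or $\Gamma$ has a finite-dimensional complex representation with infinite image.
\end{prop}

\begin{proof}
Let $\phi$ be a harmonic map as in Theorem~\ref{MKS}. The form $\partial\bar\partial\phi$ descends to $X$ as a form with values in a flat unitary Hilbert bundle. It is primitive because $\phi$ is harmonic, and it is exact. By Stokes' theorem and the Hodge--Riemann relations, it vanishes. So $\partial\phi$ is a closed holomorphic form on the simply connected manifold $M$. Its primitive is a nonconstant holomorphic map $F\colon M\to\mathcal H$ to the complexified Hilbert space, and $F$ is equivariant for an affine isometric action. We assume that $F$ has rank at most~$1$ everywhere, and we produce a linear representation.

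Let $Z\subset M$ be the zero set of $dF$. It is a proper $\Gamma$-invariant analytic subset, so $M_0=M\sm Z$ is connected and $X_0=M_0/\Gamma$ is Zariski open in $X$. Near each point of $M_0$, the map $F$ is a submersion onto a one-dimensional complex submanifold of $\mathcal H$. The germs of such submanifolds, with the sheaf topology, form a one-dimensional complex manifold, which is Hausdorff by the identity theorem. Assigning to $x$ the germ of the image of $F$ at $x$, we get a holomorphic submersion of $M_0$ onto a connected open subset $\Sigma$ of this manifold. Thus $\Sigma$ is a Riemann surface immersed in $\mathcal H$, and in particular it is noncompact. The group $\Gamma$ acts on $\Sigma$, preserving the induced metric.

The image $\Gamma'$ of $\Gamma$ in $\Aut(\Sigma)$ is infinite. For otherwise $F$ would descend to a finite covering of $X$ and would be constant. If $\pi_1(\Sigma)$ is abelian, then $\Sigma$ is a disk, a plane, a punctured disk, a punctured plane, or an annulus. In that case $\Aut(\Sigma)\subset\mathrm{PGL}_2(\C)$, and we are done.

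Suppose that $\pi_1(\Sigma)$ is not abelian. Then $\Aut(\Sigma)$ acts properly discontinuously, and we get a nonconstant holomorphic map $h\colon X_0\to\Sigma/\Gamma'$. Let $\theta$ be the form on $X$ induced by $\ddbar\|F\|^2$. On $X_0$ it is the pullback under $h$ of an area form. Since $\int_X\omega\wedge\theta<\infty$, almost every fiber of $h$ has finite area. The map $F$ is constant on each connected component of $Z$, so $F(Z)$ is countable. Hence only countably many points of $\Sigma$ lie over $F(Z)$. We may therefore choose a regular value $c$ of $h$ such that $h^{-1}(c)$ has finite area and no point of $\Sigma$ above $c$ lies over $F(Z)$.

By Bishop's theorem~\cite{Bi}, the closure $D$ of $h^{-1}(c)$ in $X$ is a curve. On each irreducible component of $\Upsilon^{-1}(D)$, the map $F$ is constant, with a value outside $F(Z)$. So $\Upsilon^{-1}(D)$ does not meet $Z$, and $h^{-1}(c)=D$ is compact. Since $h$ is a submersion along $D$, a connected component of $D$ moves in a family of disjoint homologous smooth curves on which $\theta$ vanishes. These curves lie in fibers of a fibration $p\colon X\to T$ and have classes proportional to the fiber class (see \cite[Theorem~2.1]{To}). As $\theta$ is semipositive, it vanishes on every fiber of $p$.

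It follows that $F$ is constant on each connected component of the lifting of a smooth fiber. The fiber group $Q$ is normal, so it preserves each such component. Hence $F$ is $Q$-invariant, and $Q$ acts trivially on $\Sigma$. Thus $\Gamma/Q$ is infinite, and it is linear by the facts recalled in Section~\ref{prelim}.
\end{proof}

\section{The main result}\label{proof}

Theorem~\ref{fibered} does not apply when the fiber group is amenable. For fibrations which are not exceptional, the following lemma lets us return to Proposition~\ref{big} in that case.

\begin{lem}\label{linear}
Let $Q$ be the fiber group of a fibration of $X$, and assume that $\Gamma/Q$ is infinite. If some subgroup of finite index in $Q$ has infinite abelianization, then $\Gamma$ has a finite-dimensional complex representation under which $Q$ has infinite image.
\end{lem}

\begin{proof}
Since $Q$ is finitely generated, it has a characteristic subgroup $Q_1$ of finite index with $H_1(Q_1,\C)\neq0$. The group $\Gamma/Q_1$ is an extension of $\Gamma/Q$ by a finite group. Passing to a subgroup of finite index, we may make this a central extension of a closed orientable surface group of positive genus. Such an extension splits over any covering of the surface whose degree is divisible by the order of the kernel. We thus get a subgroup $\Gamma_1$ of finite index in $\Gamma$ and an exact sequence
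\[
1\longrightarrow Q_1\longrightarrow\Gamma_1\longrightarrow\Lambda\longrightarrow1,
\]
in which $\Lambda$ is such a surface group.

Let $V$ be a nonzero irreducible quotient of the $\Lambda$-module $H_1(Q_1,\C)$. The image of $Q_1$ spans $V$, so it is infinite. Pushing out, we get a homomorphism from $\Gamma_1$ to an extension $\widehat\Lambda$ of $\Lambda$ by $V$.

If $V$ is not the trivial module, then $H^2(\Lambda,V)\cong H_0(\Lambda,V)=0$ by Poincar\'e duality. So $\widehat\Lambda=V\rtimes\Lambda$, and this group acts affinely on $V$, with $V$ acting by translations. If $V$ is the trivial module $\C$, then the class of the extension is the cup product of two classes in $H^1(\Lambda,\C)$. So $\widehat\Lambda$ has a homomorphism to the complex Heisenberg group which is injective on $V$. In either case we get a representation of $\Gamma_1$ under which $Q_1$ has infinite image. The induced representation of $\Gamma$ has the required property.
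\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Assume that $M$ contains no infinite chain. By Propositions~\ref{alternative} and~\ref{big}(b), we may assume that $\Gamma$ has a linear representation with infinite image. By Theorem~\ref{EKPR}, $X$ then has an infinite Galois covering $Y$ which is holomorphically convex. Its Remmert reduction $S$ has dimension $1$ or $2$. In the second case, Proposition~\ref{big}(a) applies.

Suppose that $\dim S=1$. The covering group acts properly discontinuously on $S$, and $X$ maps onto the quotient curve. Let $p\colon X\to T$ be the Stein factorization of this map, and let $Q$ be its fiber group. The fibers of $p$ lift to compact curves in $Y$, so $Q$ has finite image in the covering group of $Y$. Hence $\Gamma/Q$ is infinite, and we have the proper map $M/Q\to B$ of~\eqref{lifted}. Since $p$ is not exceptional, one of the following three cases occurs.

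\emph{The group $Q$ is finite.} Then $M\to B$ is proper, and $M$ is holomorphically convex.

\emph{The group $Q$ is nonamenable.} Then Theorem~\ref{fibered} applies to the covering $M\to M/Q$.

\emph{A subgroup of finite index in $Q$ has infinite abelianization.} Let $\rho_0$ be a representation of $\Gamma$ with kernel $Q$, and let $\rho_1$ be a representation given by Lemma~\ref{linear}. By Theorem~\ref{EKPR}, there is a normal subgroup $H\subset\ker(\rho_0\oplus\rho_1)$ such that $M/H$ is holomorphically convex. Since $H\subset Q$, the surface $M/H$ maps to $B$, and every irreducible compact curve in $M/H$ lies in a fiber of this map. Since $Q/H$ is infinite, the general fiber has no compact component. So compact curves do not cover $M/H$, and its Remmert reduction has dimension~$2$. Proposition~\ref{big}(a) again applies.

Thus $M$ is holomorphically convex in every case. The converse was noted in the introduction. If $\Gamma$ is large, then $M$ has no compact curve. It therefore has no infinite chain and is equal to its Remmert reduction, so it is Stein.
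\end{proof}

\begin{proof}[Proof of Corollary~\ref{topological}]
Apply Theorem~\ref{fibered} to the map~\eqref{lifted}. It shows that $M$ is holomorphically convex if and only if it contains no infinite chain. An irreducible curve in $X$ is small if and only if the irreducible components of its lifting are compact. A connected curve $Z\subset X$ has infinite fundamental group image if and only if the connected components of $\Upsilon^{-1}(Z)$ are noncompact.

So a connected union of small curves with infinite image gives an infinite chain. Conversely, an infinite chain in $M$ lies over a single point of $B$. Its image $Z$ in $X$ is then a connected union of small components of a fiber. Some connected component of $\Upsilon^{-1}(Z)$ contains the chain and is therefore noncompact.
\end{proof}

\end{document}
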